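\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\PP{\mathbb{P}}
\newcommand\EE{\mathbb{E}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\cT{\mathcal{T}}
\newcommand\cB{\mathcal{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\one{\mathbf{1}}
\newcommand\ii{\mathrm{i}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{The limiting spectral law for percolation on expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G_n$ be any locally convergent sequence of expander graphs with degrees between $3$ and a constant, and let $A_n$ be the adjacency matrix obtained by keeping each directed edge of $G_n$ independently with probability $p$. We show that, for every $p\in(0,1)$, the distribution of the eigenvalues of $A_n$ converges in probability to the Brown measure of the limiting operator. The same holds for every finitely supported rational weight distribution with an atom at zero.

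The known limit laws for discrete matrices of this sparsity, due to Sah, Sahasrabudhe and Sawhney and to He and Huang, concern models that are invariant under relabelling the vertices. Here the geometry is deterministic and each row carries only boundedly many random bits. The proof finds the randomness it needs in rare local configurations of logarithmic size.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{spectral distribution} of an $n\times n$ matrix $M$ with eigenvalues $\lambda_1,\dots,\lambda_n$ is the measure
\[\mu_M=n^{-1}\sum_j\delta_{\lambda_j}.\]
For Hermitian matrices of bounded norm, the limit of $\mu_M$ is determined by moments. For non-Hermitian matrices it is not, and changing one entry can move all the eigenvalues. Limit laws therefore depend on showing that the randomness in the matrix prevents this instability. This gets harder as the matrix gets sparser, particularly when the entries are discrete.

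Tao and Vu \cite{TV} proved the circular law for dense iid matrices; see \cite{BC} for its long history. Rudelson and Tikhomirov \cite{RT} extended it to sparse iid matrices whose mean degree tends to infinity, and Sah, Sahasrabudhe and Sawhney \cite{SSS1} found a short dynamic proof of that extension. The same authors then treated bounded mean degree \cite{SSS2}.

\begin{theorem}[Sah, Sahasrabudhe and Sawhney]\label{thm:SSS}
Fix $d>0$. If $A_n$ has iid $\mathrm{Ber}(d/n)$ entries, then $\mu_{A_n}$ converges in probability to a deterministic measure.
\end{theorem}

The other classical model of bounded degree was settled recently \cite{HH}.

\begin{theorem}[He and Huang]\label{thm:HH}
Fix $d\ge2$. If $A_n$ is the adjacency matrix of a uniformly random $d$-regular digraph, then $\mu_{A_n}$ converges in probability to the oriented Kesten--McKay law.
\end{theorem}

Both proofs use the fact that any vertex may be joined to any other. Much less is known when the non-zero entries must lie on a prescribed sparse graph. Han and Song \cite{HS} proved the circular law for every doubly stochastic variance profile whose largest entry tends to zero, under a continuity assumption that excludes atoms. They also showed that atoms are a real obstruction: for some such profiles, and entries taking the values $0,\pm\sqrt2$, the limit is $\delta_0$. For discrete entries, Han \cite{Han} treated periodic block band matrices of bandwidth $W\gg\log n$. In these results the degree tends to infinity.

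In this paper we prove a limit law for discrete entries on a deterministic graph of bounded degree. A \emph{$(D,\gamma)$-expander} is a simple graph with all degrees in $[3,D]$ whose Laplacian has second smallest eigenvalue at least $\gamma>0$. We write $A\sim\Delta_G(\xi)$ if the entries $A_{xy}$, over ordered pairs of adjacent vertices of $G$, are independent copies of $\xi$ and all other entries vanish. We assume that
\begin{equation}\label{eq:xi}
\xi\text{ takes finitely many values, all in }\Q(\ii),\qquad 0<\PP(\xi=0)<1.
\end{equation}
The case $\xi\sim\mathrm{Ber}(p)$ is directed bond percolation on $G$.

Suppose that $G_n$ converges locally, in the sense of Benjamini and Schramm, to a random rooted graph $(\mathbf G,o)$, and let $\mathbf A\sim\Delta_{\mathbf G}(\xi)$. This is a bounded element of a von Neumann algebra with trace $\tau(T)=\EE\langle\delta_o,T\delta_o\rangle$; see \cite{AL}. Its \emph{Brown measure} \cite{Br} is $(2\pi)^{-1}\Delta U$, where $U$ is the decreasing limit, as $t\to\infty$, of the subharmonic functions
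\[U_t(z)=\tfrac12\,\tau\log\big((\mathbf A-z)^*(\mathbf A-z)+e^{-t}\big).\]

\begin{theorem}\label{thm:main}
Let $\xi$ satisfy \eqref{eq:xi}. Let $G_n$ be $(D,\gamma)$-expanders, with $|G_n|\to\infty$, which converge locally to $(\mathbf G,o)$, and let $A_n\sim\Delta_{G_n}(\xi)$. Then $\mu_{A_n}$ converges weakly in probability to the Brown measure of $\mathbf A$.
\end{theorem}

The theorem covers every percolation parameter, critical or not, and every positive spectral gap. The limit need not be a tree: it applies, for example, to the Cayley graphs of $\mathrm{SL}_3(\Z/q\Z)$ with respect to the elementary matrices. We deduce it from an estimate for the small singular values which is uniform over all expanders.

\begin{theorem}\label{thm:quant}
Let $\xi$ satisfy \eqref{eq:xi}, let $G$ be a $(D,\gamma)$-expander on $n$ vertices and let $A\sim\Delta_G(\xi)$. For $r_0>0$ and $2\le t\le\sqrt n$,
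\[\EE\int_{|z|\le r_0}\frac1n\sum_{j=1}^n\log\Big(1+\frac{e^{-t}}{\sigma_j(A-z)^2}\Big)\,d^2z\le C(\log t)^{-1/4},\]
where $C$ depends only on $D,\gamma,\xi$ and $r_0$.
\end{theorem}

The proof uses expansion, bounded degree, the atom at zero and the rationality of the weights. In particular it does not cover boxes in $\Z^d$ or pure random signs, and it does not contain Theorem~\ref{thm:SSS} or Theorem~\ref{thm:HH}.

\section{Description of the argument}

Put $H=A-z$ and
\[L_t(H)=\log\det(H^*H+e^{-t}),\qquad L_\infty(H)=\log|\det H|^2.\]
Our task is to show that $L_t-L_\infty$ is small compared with $n$. Rather than estimate the least singular value, we increase $t$ in long steps and bound the loss in each step.

We work at algebraic shifts $z$, where every principal $k\times k$ minor of $H$ has modulus at least $e^{-O(k)}$. Integrality has been used to control determinants since L\"uck \cite{Lu}. He and Huang \cite{HH} combined such a bound at rational shifts with expansion and local switchings, and our argument has this much in common with theirs. For us, the bound says that if the tiny singular values make a large contribution, then the corresponding near-kernel vectors have large support.

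At scale $t$ we examine about $n(\log t)^6/t$ connected sets of size $O(\log t)$, which we call \emph{holes}. There are so few of them that we can take them to be places where $A$ happens to display a pattern of our choice. Holes are built from random walks, so they are very unlikely to miss a fixed large set \cite{AKS}. The support of the near-kernel is not a fixed set, but it can be recovered from a small set of vertices. A union bound then shows that it reaches most holes.

A pattern on a hole can act on the rest of the matrix as a perturbation of rank one, which we call a \emph{link}. We use two kinds. A \emph{collector} gathers input from the whole boundary of its hole. Collectors show that the loss between scales $17t/20$ and $t$ is $O(n(\log t)^{-1/3})$. This is not summable over scales. A \emph{tunable link} has one input and one output, but its weight takes $\exp((\log t)^{1-o(1)})$ values. We use Gurvits's inequality for mixed discriminants \cite{Gu} to show that tunable links lift the deep singular values all at once. This takes us from $t$ to $t\exp((\log t)^{0.99})$ at almost the same cost, and these costs are summable.

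Rare local configurations also appear in \cite{SSS2}, in the form of rows of unusually high degree, and Gurvits's inequality is applied to permanents in \cite{HS}.

Section~\ref{sec:prelim} contains the deterministic estimates and Section~\ref{sec:holes} introduces holes and links. Section~\ref{sec:reach} gives the union bound. Sections~\ref{sec:single} and~\ref{sec:step} prove the two scale estimates. In Sections~\ref{sec:finish} and~\ref{sec:supply} we pass from algebraic shifts to an integral over $z$. The constructions of holes and links are in Appendix~\ref{sec:app}.

\section{Some preliminaries}\label{sec:prelim}

We fix $D,\gamma,\xi,r_0$, and constants $C,c>0$ depend only on these. Dividing $\xi$ by one of its non-zero values changes $r_0$ by a constant factor and $t$ by an additive constant. We therefore assume that $1$ is a value of $\xi$. We write $M[I,J]$ for a submatrix, $M[I]=M[I,I]$, and $\one_P$ for the diagonal projection onto a set $P$ of vertices.

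The \emph{length} of a polynomial is the sum of the moduli of its coefficients. For $b\ge1$, call $z$ \emph{$b$-arithmetic} if $|z|\le r_0+2$ and the following hold.
\begin{enumerate}[({A}1)]
\item If $r\ge1$ and $f\in\Z[\ii][x]$ has degree at most $r$ and length at most $e^r$, then $f(z)=0$ or $|f(z)|\ge e^{-br}$.
\item There is a non-archimedean absolute value $|\cdot|_*$ on $\Q(\ii,z)$ with $|z|_*>1$ and $|a|_*\le1$ for every value $a$ of $\xi$.
\end{enumerate}

Through Section~\ref{sec:step} we assume that $t$ is sufficiently large, that $z$ is $b$-arithmetic, and that
\begin{equation}\label{eq:range}
t\le n/(\log n)^2,\qquad b\le(\log t)^{3/5}.
\end{equation}
With a small constant $c_0\le1$, chosen in Section~\ref{sec:holes}, we put
\[R=\lfloor c_0\log t\rfloor,\quad \ell=\lceil(\log R)^2\rceil,\quad K=R^{1/25},\quad\theta=R^{-1/3},\quad h=t/20,\quad N=nR^6/t.\]

Let $A$ be any matrix supported on the edges of $G$ whose entries are values of $\xi$, and let $H=A-z$. Then $\|H\|\le C$. A principal $k\times k$ minor of $H$ is non-zero, because the term $\pm z^k$ strictly dominates the others in $|\cdot|_*$. After clearing denominators, every $k\times k$ minor is a polynomial in $z$ of degree at most $k$ and length at most $C^k$. So (A1) gives
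\begin{equation}\label{eq:minor}
|\det H[Q]|\ge e^{-Cb|Q|}\qquad\text{for all }Q.
\end{equation}
Since $bR=O(R^{8/5})$, Cramer's rule and (A1) also give the following.

\begin{lemma}\label{lem:local}
If $|Y|\le CR$ then $\|H[Y]^{-1}\|\le e^{R^2}$, and each non-zero entry of $H[Y]^{-1}$ has modulus at least $e^{-R^2}$. Two such entries, possibly for different $A$ and $Y$, are equal or differ by at least $e^{-R^2}$.
\end{lemma}

For a positive definite matrix $M$, define
\[\kappa_s(M)=\log\det(I+e^{-s}M^{-1}),\qquad Q_s(M)=\{j:(M^{-1})_{jj}>e^s\}.\]
The first quantity measures the contribution of the eigenvalues below $e^{-s}$. It decreases as $s$ or $M$ increases, and $\kappa_s(e^aM)=\kappa_{s+a}(M)$. The set $Q_s(M)$ plays the role of the support of the near-kernel.

\begin{lemma}\label{lem:det}
Let $M$ be $H^*H+\Lambda$ or $HH^*+\Lambda$, where $\Lambda$ is diagonal and $0\le\Lambda\le3I$. Let $s>0$. Then $\kappa_s(M)\le Cbn$, and the following hold.
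\begin{enumerate}[(a)]
\item If $P\cap Q_s(M)=\emptyset$ and $a,a'\ge0$, then $\kappa_{a+a'}(M)\le\kappa_{a'}(M+\one_P)+ne^{s-a}$.
\item $\kappa_{3s}(M)\le Cb|Q_s(M)|+Cne^{-s}$.
\item Every set $P$ has a subset $Z$ with $|Z|\le C_1bn/s$ and $P\cap Q_s(M+\one_Z)=\emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof}
The matrix $M[Q]$ dominates $H[Q]^*H[Q]$ or $H[Q]H[Q]^*$. Hence $\det M[Q]\ge e^{-Cb|Q|}$ by \eqref{eq:minor}. As $\|M\|\le C$, the first claim follows.

For (a), let $M_1=M+e^{-a}\one_P$. We have
\[\log\det M_1-\log\det M\le e^{-a}\operatorname{tr}(M^{-1}\one_P)\le ne^{s-a}.\]
Since $M\le M_1$, this gives $\kappa_{a+a'}(M)\le\kappa_{a+a'}(M_1)+ne^{s-a}$. Now use $M_1\ge e^{-a}(M+\one_P)$.

For (b), let $Q=Q_s(M)$ and let $P$ be its complement. Writing $v=v_Q+v_P$, we have $v_Q^*Mv_Q\le2v^*Mv+C\|v_P\|^2$. Thus $M+\one_P\ge c\,(M[Q]\oplus I)$, and so
\[\kappa_s(M+\one_P)\le\log\det(I+CM[Q]^{-1})+Cne^{-s}\le Cb|Q|+Cne^{-s}.\]
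Apply (a) with $a=2s$ and $a'=s$.

For (c), start from $Z=\emptyset$ and add a point of $P\cap Q_s(M+\one_Z)$ as long as there is one. Such a point is new, because $((M+\one_Z)^{-1})_{jj}\le1$ for $j\in Z$. Each addition multiplies $\det(M+\one_Z)$ by more than $e^s$, and this determinant stays between $e^{-Cbn}$ and $C^n$.
\end{proof}

We call a set of vertices \emph{small} if it has at most $C_1bn/h$ elements. The number of small sets is at most
\begin{equation}\label{eq:small}
\exp(Cbn\log t/t)\le\exp(N/R^4).
\end{equation}

\section{Holes and links}\label{sec:holes}

Here we describe the local structures that we use and explain how to find them in $A$. The three lemmas of this section are proved in Appendix~\ref{sec:app}.

A \emph{hole} is a connected set $Y$ of vertices, together with a spanning tree $\cT$ of $G[Y]$ and a path in $\cT$, called the \emph{spine}. The subtree hanging from a spine vertex, including that vertex, is its \emph{bush}. A \emph{leg} is an edge of $\cT$ from the spine to a vertex off the spine.

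\begin{lemma}\label{lem:hole}
There is a random hole $Y$ with the following properties.
\begin{enumerate}[({H}1)]
\item $|Y|\le CR$, and $\PP(x\in Y)\le CR/n$ for every vertex $x$.
\item $\PP(Y\cap Q=\emptyset)\le2\exp(-cR|Q|/n)$ for every set $Q$.
\item The spine has at least $R/\ell$ vertices, every bush has at most $\ell^3$ vertices, and among any $3\ell$ consecutive spine vertices one has a leg.
\end{enumerate}
\end{lemma}

A \emph{port} of $Y$ is a vertex outside $Y$ with a neighbour in $Y$. There are at most $CR$ ports. For each port $j$ we fix a neighbour $a(j)\in Y$. A \emph{pattern} on $Y$ assigns $0$ or $1$ to every entry $A_{xy}$ such that $xy$ is an edge meeting $Y$. We say the arc $x\to y$ is \emph{open} if $A_{yx}=1$. The \emph{empty} pattern has no open arcs. We choose $c_0$ so that $A$ agrees with any given pattern with probability at least $t^{-1/10}$.

A \emph{link with output $i$} is a pattern in which the only open arc leaving $Y$ is $a(i)\to i$. Its \emph{functional} is
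\[\varphi(v)=e_{a(i)}^{T}(z-A[Y])^{-1}A[Y,Y^c]\,v_{Y^c}=\sum_{j\text{ a port}}\varphi_jv_j.\]
The Schur complement of $H[Y]$ in $H$ is then $H[Y^c]$ with $\varphi$ added to row $i$.

\begin{lemma}[Tunable links]\label{lem:tunable}
For any ports $i,j$ there are at least $\exp(R/\ell^3)$ links with output $i$ whose functionals are $\varphi(v)=wv_j$, with distinct weights $w$.
\end{lemma}

\begin{lemma}[Collectors]\label{lem:collector}
For each port $i$ there is a random link with output $i$ which has the following property. If $(w_j)$ are vectors in a Hilbert space, indexed by the ports, and at least $K$ of them have norm at least $1$, then
\[\PP\Big(\Big\|\sum_j\varphi_jw_j\Big\|<e^{-R^3}\Big)\le R^{-3}.\]
\end{lemma}

We need a slightly more general model. We allow a \emph{frozen set} $V_0$ of at most $nt^{-1/2}$ vertices. The entries of $A$ on edges meeting $V_0$ are arbitrary deterministic values of $\xi$, and the other entries on edges are iid as before.

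Sample $m_0=\lceil Nt^{1/10}\rceil$ independent holes, independently of $A$, and index them by $g$. Call a hole \emph{valid} if it is at distance at least $3$ from $V_0$ and from every other sampled hole. In particular, valid holes share no ports. By (H1), a given hole is invalid with probability at most $(CR/n)(|V_0|+CRm_0)\le t^{-1/3}$.

Suppose each hole $g$ comes with a law $\nu_g$ on its patterns, depending only on that hole. Put $\rho=N/m_0\le t^{-1/10}$. Independently for each valid $g$, draw a pattern $\pi$ from $\nu_g$. If $A$ agrees with $\pi$, declare $g$ \emph{active} with probability $\rho/\PP(A\text{ agrees with }\pi)$. Let $\cX$ be the set of active holes. Given the sampled holes, a valid $g$ is active with pattern $\pi$ with probability $\rho\nu_g(\pi)$, independently of what happens elsewhere. This has two consequences.
\begin{enumerate}[({M}1)]
\item Given the sampled holes, a set $\cY$ of valid holes, and the entries on edges not meeting these holes, the probability that $\cY\subseteq\cX$ is $\rho^{|\cY|}$.
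\item Given the sampled holes, the set $\cX$, and the entries on edges not meeting active holes, the patterns of $A$ on the active holes are independent with laws $\nu_g$.
\end{enumerate}
Also $\EE|\cX|\le N$, and the inequalities of Markov and Chernoff give
\begin{equation}\label{eq:size}
\PP(N/2\le|\cX|\le2N)\ge1-R^{-3}.
\end{equation}
For a set $\cY$ of holes, we write $H^{\cY}$ for the matrix obtained from $H$ by setting to zero all entries of $A$ on edges meeting these holes.

\section{Near-kernel vectors reach most holes}\label{sec:reach}

The next lemma is where we use the sampling property (H2). It holds for any choice of the laws $\nu_g$.

\begin{lemma}\label{lem:reach}
With probability at least $1-e^{-N/R^3}$ the following holds. Let $\cY\subseteq\cX$ have $|\cY|\ge N/R^3$, let $Z$ be small, let $\lambda\in\{0,e^{-t}\}$ and let $s\in\{h,12h\}$. Let $M$ be
\[(H^{\cY})^*H^{\cY}+\lambda+\one_Z\qquad\text{or}\qquad H^{\cY}(H^{\cY})^*+\lambda+\one_Z.\]
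If $\kappa_{s+5h}(M)>\theta n$, then at least two thirds of the holes in $\cY$ have at least $K$ ports in $Q_s(M)$.
\end{lemma}
\begin{proof}
We treat the first form of $M$; for the second, exchange rows and columns. Fix $Z,\lambda,s$ and index sets $\cY'\subseteq\cY$ with $|\cY|=k\ge N/R^3$ and $|\cY'|\ge k/3$. Put $Q=Q_s(M)$. Let $\cB$ be the event that the holes in $\cY$ are valid, that $\kappa_{s+5h}(M)>\theta n$, and that every hole in $\cY'$ has fewer than $K$ ports in $Q$. Neither $\cB$ nor $Q$ depends on the entries on edges meeting the holes in $\cY$. So by (M1),
\[\PP(\cY\subseteq\cX,\ \cB)=\rho^k\,\PP(\cB).\]

To bound $\PP(\cB)$ we refill the holes in $\cY'$, which hides their positions. Let $\cF$ be the event that $A_{xj}=0$ whenever $x$ lies in a hole of $\cY'$ and $j\in Q$ is a port of that hole. Then $\PP(\cB\cap\cF)\ge e^{-CK|\cY'|}\,\PP(\cB)$.

Suppose that $\cB\cap\cF$ holds. Let $P$ consist of the vertices of the holes in $\cY'$, together with their ports outside $Q$. The vertices of these holes are isolated in $H^{\cY}$, so they satisfy $(M^{-1})_{xx}\le|z|^{-2}\le e^h$. Hence $P\cap Q=\emptyset$, and Lemma~\ref{lem:det}(a) gives
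\[\kappa_{4h}(M+\one_P)\ge\theta n/2.\]
Let $M_0$ be defined like $M$, but with $H^{\cY\setminus\cY'}$ in place of $H^{\cY}$. On $\cF$, these two matrices have the same columns outside $P$. Therefore $M_0+\one_P\le C(M+\one_P)$, and so $\kappa_{3h}(M_0+\one_P)\ge\theta n/2$.

By Lemma~\ref{lem:det}(c) there is a small $Z'\subseteq P$ for which $Q'=Q_h(M_0+\one_{Z'})$ is disjoint from $P$. As $\kappa_{3h}(M_0+\one_{Z'})\ge\theta n/2$, Lemma~\ref{lem:det}(b) gives
\[|Q'|\ge c\theta n/b\ge nR^{-19/20}.\]
Thus every hole in $\cY'$ misses the large set $Q'$. But for fixed $Z'$, the set $Q'$ is a function of $A$ and of the holes in $\cY\setminus\cY'$. The holes in $\cY'$ are independent of these. So (H2) and \eqref{eq:small} give
\[\PP(\cB)\le e^{N/R^4}\big(2e^{CK-cR^{1/20}}\big)^{|\cY'|}\le\exp(-c'R^{1/20}k).\]
There are at most $(2em_0/k)^k$ pairs $(\cY,\cY')$, and $(2em_0\rho/k)^k\le(2eR^3)^k$. There are at most $8e^{N/R^4}$ choices of $Z,\lambda,s$ and the form of $M$. The total failure probability is therefore at most $\sum_{k\ge N/R^3}e^{-2k}\le e^{-N/R^3}$.
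\end{proof}

\section{Control of a single scale}\label{sec:single}

In this section we bound the loss between two comparable scales.

\begin{prop}\label{prop:single}
In the model with a frozen set,
\[\EE\big[L_{17t/20}(H)-L_t(H)\big]\le3\theta n.\]
\end{prop}

The idea is as follows. If the loss is large, then almost every collector detects a right near-kernel vector. This forces the left near-kernel vectors to be tiny at its output. Since the outputs are random ports, that contradicts Lemma~\ref{lem:reach}.

\begin{proof}
Let $\nu_g$ give the empty pattern with probability $1/2$, and otherwise a collector whose output $i_g$ is a uniformly random port. Call an active hole \emph{linked} in the second case. Put
\[M=H^*H+e^{-t},\qquad M'=HH^*+e^{-t},\qquad\kappa=\kappa_{17h}(M)=\kappa_{17h}(M').\]
Then $L_{17t/20}-L_t\le\kappa\le Cbn$. It therefore suffices to show that the event $\cE=\{\kappa>2\theta n\}$ has probability $O(R^{-2})$. Call a linked hole \emph{exceptional} if $i_g\in Q_{9h}(M')$.

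\smallskip
\noindent\emph{Step 1: on $\cE$ there are few exceptional holes.}
For $g\in\cX$, write $H^g=H^{\{g\}}$ and $M_g=(H^g)^*H^g+e^{-t}$. Call $g$ \emph{deaf} if $\kappa_{17h}(M_g)>\theta n$ and $g$ has fewer than $K$ ports in $Q_{12h}(M_g)$.

If $\cY$ is the set of deaf empty holes, then $H^{\cY}=H=H^g$ for all $g\in\cY$. So $|\cY|<N/R^3$ on the event of Lemma~\ref{lem:reach}. Deafness of $g$ does not depend on the pattern on $g$. By (M2), the expected number of deaf holes is therefore
\[2\,\EE|\cY|\le2N/R^3+2m_0e^{-N/R^3}\le3N/R^3.\]

The matrices $H$ and $H^g$ differ by a matrix of rank at most $CR$. By interlacing of singular values, $|\kappa-\kappa_{17h}(M_g)|\le CRt\le\theta n$. Hence on $\cE$, every active hole that is not deaf has at least $K$ ports in $Q_{12h}(M_g)$.

Condition on $H^g$, suppose that $g$ has $K$ such ports, and suppose that $g$ is linked. Apply Lemma~\ref{lem:collector} to the rows of $e^{-6h}M_g^{-1/2}$. With probability at least $1-R^{-3}$, there is a vector $v$ with
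\[v^*M_gv=1,\qquad|\varphi(v)|\ge e^{6h-R^3}.\]
We claim that $g$ is then not exceptional. Let $Y$ be the vertex set of $g$. As $Y$ is isolated in $H^g$, we may assume that $v$ vanishes on $Y$. Let $v'$ agree with $v$ off $Y$, and put $v'_Y=(z-A[Y])^{-1}A[Y,Y^c]v_{Y^c}$. Then
\[Hv'=H^gv+\varphi(v)e_{i_g},\qquad\|v'\|\le Ce^{R^2}\|v\|\le Ce^{R^2+10h}.\]
If $u^*M'u=1$, then $\|H^*u\|\le1$ and $\|u\|\le e^{10h}$. So
\[|\varphi(v)|\,|u_{i_g}|\le\|H^*u\|\|v'\|+\|u\|\|H^gv\|\le Ce^{R^2+10h}.\]
This gives $|u_{i_g}|^2\le e^{9h}$. Maximising over $u$ proves the claim.

Thus the number of exceptional holes, multiplied by the indicator of $\cE$, has expectation at most $4N/R^3$. By Markov's inequality,
\begin{equation}\label{eq:exc}
\PP(\cE\text{ holds and more than }N/R\text{ holes are exceptional})\le4R^{-2}.
\end{equation}

\smallskip
\noindent\emph{Step 2: few exceptional holes is unlikely on $\cE$.}
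Outside an event of probability $O(R^{-3})$, the conclusion of Lemma~\ref{lem:reach} holds and the number of linked holes lies in $[N/5,2N]$. Suppose in addition that $\cE$ holds with at most $N/R$ exceptional holes. Now let $\cY$ be the set of the other linked holes, so that $|\cY|\ge N/6$. Put $P=\{i_g:g\in\cY\}$. By Lemma~\ref{lem:det}(a),
\[\kappa_{7h}(M'+\one_P)>\theta n.\]

For a hole $Y$ of $\cY$ with output $i$, and any vector $u$, we have $(H^*u)_Y=H[Y]^*u_Y+u_ie_{a(i)}$. Thus
\[\|u_Y\|\le e^{R^2}\big(\|(H^*u)_Y\|+|u_i|\big).\]
The non-zero rows of $H-H^{\cY}$ lie in $P$ or in these holes. Setting $M''=H^{\cY}(H^{\cY})^*+e^{-t}$, we deduce that $M''+\one_P\le e^h(M'+\one_P)$. Hence $\kappa_{6h}(M''+\one_P)>\theta n$. By Lemma~\ref{lem:det}(c) and Lemma~\ref{lem:reach}, there is a small set $Z$ for which $Q=Q_h(M''+\one_Z)$ has the following property:
\begin{equation}\label{eq:miss}
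\text{at least $N/9$ holes of $\cY$ have $K$ ports in $Q$, but $i_g\notin Q$ for all $g\in\cY$.}
\end{equation}

Condition on the sampled holes, on which of them are active and which are linked, and on the entries away from the linked holes. For fixed $\cY$ and $Z$, the set $Q$ does not depend on the patterns on $\cY$. So \eqref{eq:miss} has probability at most $\exp(-cNK/R)$. The set $\cY$ omits at most $N/R$ linked holes, so there are at most $(2eR)^{N/R}e^{N/R^4}$ pairs $(\cY,Z)$. As $K\gg\log R$, the union bound is at most $R^{-3}$. With \eqref{eq:exc}, this gives $\PP(\cE)=O(R^{-2})$.
\end{proof}

\section{A step between scales}\label{sec:step}

We now show that a much longer range of scales can be crossed at almost the same cost. From here on $A\sim\Delta_G(\xi)$, with no frozen set.

\begin{prop}\label{prop:step}
Suppose that $b\le(\log t)^{5/9}$, and put $T=t\exp((\log t)^{0.99})$. Then
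\[\EE\big[L_t(H)-L_T(H)\big]\le n(\log t)^{-3/10}.\]
\end{prop}

In this section $\nu_g$ chooses two independent uniform ports $i_g,j_g$, and then a uniform tunable link from Lemma~\ref{lem:tunable}, of weight $w_g$. By Lemma~\ref{lem:local}, the possible weights are $e^{-R^2}$-separated and have modulus at most $e^{R^2}$. Put
\[B=H^{\cX},\qquad\Gamma=\big((B^{-1})_{j_g,i_{g'}}\big)_{g,g'\in\cX},\qquad\Sigma=\sum_{S\subseteq\cX}|\det\Gamma[S]|^2,\]
where the empty determinant is $1$.

\subsection{Anti-concentration of the weights}
At scale $T$, the weights can hardly ever cause cancellation.

\begin{lemma}\label{lem:weights}
We have $\EE L_T(H)\ge\EE\big[L_\infty(B)+\log\Sigma\big]-n/R$.
\end{lemma}
\begin{proof}
Let $H'=B+\sum_{g\in\cX}w_ge_{i_g}e_{j_g}^T$. Block elimination of the active holes gives $H'=E_1HE_2$. Here each $E_k$ has norm at most $e^{2R^2}$ and differs from $I$ by a matrix of rank at most $CR|\cX|$. All exterior powers of $E_k$ therefore have norm at most $\exp(CR^3|\cX|)$. Since
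\begin{equation}\label{eq:minors}
\det(H^*H+e^{-T})=\sum_{r=0}^ne^{-T(n-r)}\|{\textstyle\bigwedge^r}H\|_{\mathrm{HS}}^2,
\end{equation}
it follows that $L_T(H')\le L_T(H)+CR^3|\cX|$.

Condition on everything except the weights, and number $\cX$ as $1,\dots,m$. Let $F_k$ be the average of $\exp L_T(H')$ when $w_{k+1},\dots,w_m$ are replaced by independent uniform signs. We have $\det H'=\det B\cdot\det(I+\operatorname{diag}(w)\Gamma)$. Orthogonality of the monomials in the signs therefore gives $F_0\ge|\det B|^2\Sigma$.

Every minor of $H'$ is affine in $w_k$. So by \eqref{eq:minors} there are vectors $x,y$, depending on $w_1,\dots,w_{k-1}$, with
\[F_k=\|x+w_ky\|^2,\qquad F_{k-1}=\|x\|^2+\|y\|^2.\]
If two possible values of $w_k$ gave $F_k<e^{-6R^2}F_{k-1}$, we would get $\|y\|\le2e^{-2R^2}F_{k-1}^{1/2}$ and then $\|x\|\le3e^{-R^2}F_{k-1}^{1/2}$, which is impossible. So at most one value does this.

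For that value we use a cruder bound. The quantity $\exp(L_T(H')/2)$ is the volume spanned by the columns of $H'$ stacked on $e^{-T/2}I$. Each of these columns is at distance at least $e^{-T/2}$ from the span of the others. Replacing $w_k$ by a sign moves one column by at most $2e^{R^2}$. Hence $F_{k-1}\le e^{T+3R^2}F_k$ in all cases. Altogether,
\[\EE\log(F_{k-1}/F_k)\le6R^2+e^{-R/\ell^3}(T+3R^2).\]
Sum over $k$. Since $\EE|\cX|\le nR^6/t$ and $R/\ell^3\ge2(\log t)^{0.99}$, the total loss is at most $n/R$.
\end{proof}

\subsection{A lower bound for the principal minors}
We use the following inequality \cite{Gu}.

\begin{theorem}[Gurvits]\label{thm:gurvits}
Let $P_1,\dots,P_m$ be positive semidefinite $m\times m$ matrices with positive definite sum, and let $f(x)=\det(\sum_gx_gP_g)$. The coefficient of $x_1\cdots x_m$ in $f$ is at least
\[\frac{m!}{m^m}\,\inf_{x_1,\dots,x_m>0}\frac{f(x)}{x_1\cdots x_m}.\]
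\end{theorem}

To bound the infimum, we show that however the links are split in two, either the inputs of one part control the right near-kernel or the outputs of the other part control the left near-kernel. For $S\subseteq\cX$, call $S$ \emph{right-good} or \emph{left-good} if, respectively,
\[\kappa_{6h}\big(B^*B+\one_{\{j_g:g\in S\}}\big)\le\theta n\qquad\text{or}\qquad\kappa_{6h}\big(BB^*+\one_{\{i_g:g\in S\}}\big)\le\theta n.\]

\begin{lemma}\label{lem:dichotomy}
With probability $1-O(R^{-3})$, for every $S\subseteq\cX$, either $S$ is right-good or $\cX\setminus S$ is left-good.
\end{lemma}
\begin{proof}
Assume that the events in \eqref{eq:size} and Lemma~\ref{lem:reach} hold, and that some $S$ fails. Lemma~\ref{lem:det}(c) gives small sets $Z_1$ and $Z_2$, contained in the inputs of $S$ and the outputs of $\cX\setminus S$ respectively, such that
\[Q_1=Q_h(B^*B+\one_{Z_1})\qquad\text{and}\qquad Q_2=Q_h(BB^*+\one_{Z_2})\]
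miss those inputs and those outputs respectively. So no $g\in\cX$ has both $j_g\in Q_1$ and $i_g\in Q_2$. On the other hand, by Lemma~\ref{lem:reach}, at least $|\cX|/3\ge N/6$ holes have ports in both $Q_1$ and $Q_2$.

Given the holes, $\cX$ and $B$, and for fixed $Z_1,Z_2$, these two statements hold together with probability at most $\exp(-cN/R^2)$, by (M2). A union bound using \eqref{eq:small} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:sigma}
On the event of Lemma~\ref{lem:dichotomy}, $\log\Sigma\ge\kappa_t(B^*B)-2\theta n-|\cX|$.
\end{lemma}
\begin{proof}
If $\kappa_{6h}(B^*B)\le\theta n$, the claim follows from $\Sigma\ge1$. Otherwise the empty set is neither right-good nor left-good, and so $\cX$ is right-good.

Let $m=|\cX|$ and $P_g=e_ge_g^*+\Gamma e_ge_g^*\Gamma^*$. By the Cauchy--Binet formula,
\[\frac{\det(\sum_gx_gP_g)}{x_1\cdots x_m}=\sum_{|I|=|J|}\frac{\prod_{g\in I}x_g}{\prod_{g\in J}x_g}\,|\det\Gamma[J,I]|^2.\]
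The constant term on the right is $\Sigma$. By Theorem~\ref{thm:gurvits} and $m!/m^m\ge e^{-m}$, it is enough to show that the logarithm of the right side is at least $\kappa_t(B^*B)-2\theta n$ for every $x$.

Number $\cX$ so that $x_1\le\dots\le x_m$. Let $k\ge1$ be least such that $\{1,\dots,k\}$ is right-good. Then $\{k,\dots,m\}$ is left-good. Keep only the terms with $J\subseteq\{1,\dots,k\}$ and $I\subseteq\{k,\dots,m\}$, in which the ratio of products is at least $1$. Their sum is at least $e^{\Phi(\beta,\alpha)}$, where
\[\Phi(\beta,\alpha)=\log\det\big(I+\beta B^{-1}\alpha(B^{-1})^*\big),\qquad\beta=\one_{\{j_1,\dots,j_k\}},\quad\alpha=\one_{\{i_k,\dots,i_m\}}.\]

For general diagonal matrices $0\le\beta\le\beta'$ and $0<\alpha\le I$, we have
\begin{equation}\label{eq:super}
\Phi(\beta',\alpha)-\Phi(\beta,\alpha)=\log\frac{\det(B^*\alpha^{-1}B+\beta')}{\det(B^*\alpha^{-1}B+\beta)}\le\log\frac{\det(B^*B+\beta')}{\det(B^*B+\beta)}.
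\end{equation}
Indeed, $\det(M+\beta')/\det(M+\beta)$ is a decreasing function of $M>0$. By continuity the bound also holds for $0\le\alpha\le I$. There is a symmetric bound for increments in $\alpha$, with $BB^*$ in place of $B^*B$.

Obtain $\beta'$ and $\alpha'$ from our $\beta$ and $\alpha$ by replacing each diagonal zero with $e^{-t/2}=e^{-10h}$. By \eqref{eq:super} and the choice of $k$,
\[\Phi(\beta',\alpha')-\Phi(\beta,\alpha')\le\kappa_{10h}(B^*B+\beta)\le\theta n,\]
\[\Phi(\beta,\alpha')-\Phi(\beta,\alpha)\le\kappa_{10h}(BB^*+\alpha)\le\theta n.\]
Finally $\Phi(\beta',\alpha')\ge\Phi(e^{-t/2}I,e^{-t/2}I)=\kappa_t(B^*B)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
We have $L_\infty(B)+\kappa_t(B^*B)=L_t(B)$. Off the event of Lemma~\ref{lem:dichotomy} we use $\Sigma\ge1$ and $\kappa_t(B^*B)\le Cbn$. Lemmas~\ref{lem:weights}, \ref{lem:dichotomy} and~\ref{lem:sigma} then give
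\begin{equation}\label{eq:HB}
\EE L_T(H)\ge\EE L_t(B)-3\theta n.
\end{equation}

It remains to return from $B$ to $H$. Interlacing is too crude for this at scale $t$, so we first move to a lower scale. Choose $t'=(17/20)^kt$ in $[t/R^{10},t/R^9]$, where $k=O(\log R)$.

Let $V_0$ be the union of all the sampled holes, so that $|V_0|\le CRm_0\le nt^{-1/2}$. Condition on the sampled holes, on $\cX$, and on the entries on edges meeting $V_0$. Then $B+z$ follows the model with frozen set $V_0$. The hypotheses of Proposition~\ref{prop:single} hold at every scale in $[t',t]$. Applying it $k$ times gives
\[\EE L_t(B)\ge\EE L_{t'}(B)-C\theta n\log R.\]
The matrix $H-B$ has rank at most $CR|\cX|$. So by interlacing,
\[\EE L_{t'}(B)\ge\EE L_{t'}(H)-CRNt'\ge\EE L_t(H)-Cn/R^2.\]
Combining these bounds with \eqref{eq:HB}, the total loss is at most $C\theta n\log R\le n(\log t)^{-3/10}$.
\end{proof}

\section{Finishing the proof}\label{sec:finish}

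We first sum the steps.

\begin{prop}\label{prop:point}
Let $t$ be sufficiently large, with $t\le n/(\log n)^2$. Let $z$ be $b$-arithmetic, with $b\le(\log t)^{5/9}$. Then
\[\EE\big[L_t(A-z)-L_\infty(A-z)\big]\le n(\log t)^{-1/4}.\]
\end{prop}
\begin{proof}
Put $t_*=n/(\log n)^2$ and $T(s)=s\exp((\log s)^{0.99})$. Let $t_0=t$ and $t_{k+1}=\min(T(t_k),t_*)$, stopping on reaching $t_*$. Apply Proposition~\ref{prop:step} at each $t_k$, including $t_*$. Except at the last step, $x_k=\log t_k$ satisfies $x_{k+1}=x_k+x_k^{0.99}$. Comparison with an integral gives
\[\EE\big[L_t-L_{T(t_*)}\big]\le n\sum_kx_k^{-3/10}\le Cn(\log t)^{-0.29}.\]
By \eqref{eq:minor}, every singular value of $A-z$ is at least $e^{-Cbn}$. Since $T(t_*)\ge n\log n$, we have $L_{T(t_*)}-L_\infty\le1$.
\end{proof}

A bound on a dense set of shifts is not enough, since the limiting potential is not known to be continuous. We need more than $t$ suitable shifts in each small disc. There are too few rational points of the permitted height, so we use algebraic numbers of growing degree. The following lemma is proved in Section~\ref{sec:supply}.

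\begin{lemma}\label{lem:supply}
Let $k$ be sufficiently large and let $z_0\in k^{-2}\Z[\ii]$ have $|z_0|\le r_0+1$. There is a set $S(z_0)$ of $2^{k(k-2)}$ points within distance $1/(10k^2)$ of $z_0$ which are $Ck$-arithmetic and $e^{-Ck^2}$-separated.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
Put
\[f(z)=\frac1{2n}\EE L_t(A-z),\qquad u(z)=\frac1{2n}\EE L_\infty(A-z).\]
We must bound the integral of $f-u\ge0$. This integral is at most $C$, since $\log|z|$ is locally integrable. So we may assume that $t$ is large.

Both $f$ and $u$ are subharmonic, by \eqref{eq:minors}. The measure $\mu=(2\pi)^{-1}\Delta f$ has total mass $1$, and $f$ is $e^{t/2}$-Lipschitz. Let $k=\lceil(\log t)^{0.51}\rceil$ and $r=k^{-2}$. Then $|S(z_0)|\ge t+1$, and Proposition~\ref{prop:point} applies at every point of $S(z_0)$.

Write $\chi_r$ for the uniform probability density on the disc $\{|z|\le r\}$. The function $\psi=\log|\cdot|*(\chi_r-\chi_{e^{-t}})$ satisfies $0\le\psi(w)\le\min\{t+1,\log^+(r/|w|)\}$. Moreover,
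\[f*\chi_r(z)-f(z)\le e^{-t/2}+\int\psi(z-w)\,d\mu(w).\]
By separation, for each $w$ all but at most one $z\in S(z_0)$ have $\psi(z-w)\le Ck^2$. So the average of $\psi(z-w)$ over $S(z_0)$ is at most $Ck^2$, and it vanishes unless $|w-z_0|\le2r$. Also $u*\chi_r\ge u$. Hence some $z\in S(z_0)$ has
\[(f-u)*\chi_r(z)\le(\log t)^{-1/4}+Ck^2\mu\big(\{|w-z_0|\le2r\}\big).\]
The disc of radius $r$ about $z$ contains the square of side $r$ centred at $z_0$. Multiplying by $\pi r^2$ and summing over $z_0$, we obtain
\[\int_{|z|\le r_0}(f-u)\,d^2z\le C(\log t)^{-1/4}+Ck^2r^2\le C'(\log t)^{-1/4}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We abuse notation and write $n=|G_n|$. The normalised trace of a fixed polynomial in $A_n$ and $A_n^*$ is an average of bounded local functions. Its variance is $O(1/n)$, and by local convergence its mean tends to the corresponding trace for $\mathbf A$. The norms are bounded, so polynomial approximation gives
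\[\EE\int_{|z|\le r_0}\Big|\frac1{2n}L_t(A_n-z)-U_t(z)\Big|\,d^2z\to0\]
for fixed $t$ and $r_0$. Also $U_t\to U$ in $L^1_{\mathrm{loc}}$, by monotone convergence. Apply Theorem~\ref{thm:quant}, let $n\to\infty$, and then let $t\to\infty$. This gives
\[\EE\int_{|z|\le r_0}\Big|\frac1n\log|\det(A_n-z)|-U(z)\Big|\,d^2z\to0.\]
Now integrate against $(2\pi)^{-1}\Delta\phi$, for $\phi$ smooth and compactly supported. We find that $\int\phi\,d\mu_{A_n}$ converges in probability to the integral of $\phi$ against the Brown measure. All these measures are supported in one fixed disc, so the theorem follows.
\end{proof}

\section{Proof of Lemma~\ref{lem:supply}: a supply of arithmetic shifts}\label{sec:supply}

Fix a prime $q\equiv3\pmod4$ which does not divide the denominators of the values of $\xi$. It remains prime in $\Z[\ii]$. For a large integer constant $C_2$, consider the $2^{k(k-2)}$ polynomials
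\[F(x)=1+q\Big(x^k+\sum_{j=2}^{k-1}a_jx^j+C_2^k\,k^2(x-z_0)\Big),\qquad a_j\in\{1,\dots,2^k\}.\]
They lie in $\Z[\ii][x]$ and have length at most $e^{Ck}$. Eisenstein's criterion, applied to $x^kF(1/x)$, shows that each is irreducible over $\Q(\ii)$. On the circle $|x-z_0|=1/(10k^2)$, the term containing $C_2^k$ dominates the rest. By Rouch\'e's theorem, $F$ has exactly one root $z$ inside this circle. Let $S(z_0)$ be the set of these roots.

Extend the $q$-adic absolute value to $\Q(\ii,z)$. If $|z|_*\le1$ then $|F(z)|_*=1$, which is absurd. This proves (A2).

For (A1), let $f\in\Z[\ii][x]$ have degree at most $r$ and length at most $e^r$, with $f(z)\ne0$. As $F$ is irreducible, the resultant of $F$ and $f$ is a non-zero Gaussian integer. Let $z=z_1,\dots,z_k$ be the roots of $F$. The Mahler measure $q\prod_j\max(1,|z_j|)$ is at most the length of $F$. So
\[1\le q^{\deg f}\prod_j|f(z_j)|\le|f(z)|\,e^{r(k-1)}e^{Ckr},\]
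which is (A1) with $b=O(k)$.

Finally, let $\widetilde F\ne F$ be another of our polynomials, with root $\tilde z$. The two are irreducible and have the same leading coefficient, so $\widetilde F(z)\ne0$. By (A1),
\[e^{-Ck^2}\le|\widetilde F(z)|\le e^{Ck}|z-\tilde z|.\]
So the roots are distinct and separated as claimed.\qed

\appendix
\section{Deferred constructions}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:hole}]
Let $X_0,\dots,X_R$ be the stationary walk with transition matrix $P=I-\mathcal L/(2D)$, where $\mathcal L$ is the Laplacian of $G$. Let $J$ be the projection onto the constant vectors and put $\gamma'=\gamma/(2D)$. Then $0\le P\le(1-\gamma')I+\gamma'J$. So the walk avoids a set $Q$ with probability at most
\[\|\one_{Q^c}P\one_{Q^c}\|^R\le(1-\gamma'|Q|/n)^R.\]
Call the walk \emph{good} if $\operatorname{dist}(X_s,X_{s'})\ge4$ whenever $|s-s'|\ge\ell$. This fails with probability at most $CR^2(n^{-1}+(1-\gamma')^\ell)\le1/2$. Condition the walk to be good, let $W$ be its range, and let $Y$ consist of $W$ and all its neighbours. Then (H1) and (H2) hold.

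Give each $y\in Y$ a \emph{time} $s$ with $\operatorname{dist}(y,X_s)\le1$. We take $X_s=y$ if $y\in W$, and give $X_0$ and $X_R$ the times $0$ and $R$. By goodness, the times of adjacent vertices of $Y$ differ by less than $\ell$.

Let the spine be a shortest path from $X_0$ to $X_R$ in $G[W]$. It has at least $R/\ell$ vertices, and every time is within $\ell$ of the time of a spine vertex. So every vertex of $Y$ is within distance $\ell+1$ of the spine in $G[Y]$. Let $\cT$ be the spine together with a breadth-first forest grown from it in $G[Y]$. The times in a bush differ from the time of its root by at most $\ell(\ell+1)$. So a bush has at most $C\ell^2\le\ell^3$ vertices.

The spine is an induced path and all degrees are at least $3$. Hence each spine vertex $x$ has a neighbour $y\in Y$ off the spine. In $\cT$, the vertex $y$ is joined by a leg to some spine vertex $x'$. As $\operatorname{dist}(x,x')\le2$, the times of $x$ and $x'$ differ by less than $\ell$. The spine is a shortest path in $G[W]$, so they are at distance less than $\ell$ along it. This completes (H3).
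\end{proof}

For a pattern on $Y$, call $((z-A[Y])^{-1})_{yx}$ the \emph{transmission} from $x$ to $y$. When pieces are joined in series by arcs open in the forward direction only, their transmissions multiply. A single vertex has transmission $1/z$.

\begin{lemma}\label{lem:wiring}
Let $x_1,\dots,x_m$ be a path in $\cT$. Suppose that $r\ge2$ of its vertices each have a chosen leg leading off the path.
\begin{enumerate}[(a)]
\item Open the path and a subset of these legs in both directions. The $2^r$ subsets give distinct transmissions from $x_1$ to $x_1$.
\item There are at least $2^{r/2}$ ways to open arcs on the path and these legs which give distinct non-zero transmissions from $x_1$ to $x_m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\varepsilon_k=1$ if a leg at $x_k$ is open, and $\varepsilon_k=0$ otherwise. Eliminating the legs leaves a tridiagonal matrix with diagonal entries $d_k=z-\varepsilon_k/z$ and off-diagonal entries $-1$. Let $\Delta_k$ be the determinant of its block indexed by $k,\dots,m$. This is non-zero by \eqref{eq:minor}. The transmission in (a) is $g_1=\Delta_2/\Delta_1$, where
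\[g_k=\frac1{d_k-g_{k+1}},\qquad g_{m+1}=0.\]
By downward induction, $|g_k|_*=|z|_*^{-1}$ for $k\le m$. For a second choice $\varepsilon'$ we have
\[g_k-g_k'=g_kg_k'\big((\varepsilon_k-\varepsilon_k')/z+g_{k+1}-g_{k+1}'\big).\]
Downward induction now gives $|g_k-g_k'|_*\le|z|_*^{-3}$. At the least $k$ with $\varepsilon_k\ne\varepsilon_k'$, the bracket therefore has absolute value $|z|_*^{-1}$. So $g_k\ne g_k'$, and the same identity gives $g_1\ne g_1'$. This proves (a).

By (a), one of $\Delta_1,\Delta_2$ takes at least $2^{r/2}$ values. The transmission from $x_1$ to $x_m$ is $1/\Delta_1$. If we close the arc $x_2\to x_1$ and any leg at $x_1$, it becomes $1/(z\Delta_2)$. This proves (b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tunable}]
Open $j\to a(j)$ and $a(i)\to i$, and open the path $\Pi$ from $a(j)$ to $a(i)$ in $\cT$ in the forward direction. Remove from the spine the roots of the bushes containing $a(j)$ and $a(i)$. One of the remaining stretches has at least $R/(4\ell)$ vertices. So $r\ge R/(13\ell^2)$ of its vertices have legs.

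If this stretch lies in $\Pi$, rewire it as in Lemma~\ref{lem:wiring}(b). Otherwise the stretch and its bushes are disjoint from $\Pi$. In that case, extend it in $\cT$ until it first meets $\Pi$, at a vertex $x_1$, and wire the resulting path as in Lemma~\ref{lem:wiring}(a). In both cases $w$ is a fixed power of $z$ times a factor taking at least $2^{r/2}\ge\exp(R/\ell^3)$ values.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:collector}]
Cut the spine into stretches of between $\ell^3$ and $2\ell^3$ vertices. A \emph{block} is a stretch together with its bushes. The block containing $a(i)$ is \emph{central}. Make each other block a \emph{relay} independently with probability $1/2$.

Each stretch has at least $\ell^2/4$ vertices with legs. By Lemma~\ref{lem:wiring}(b), we can wire each relay independently so that its transmission towards the central block is uniform on a set of at least $R^4$ non-zero values. Open every edge of $\cT$ that is not inside a relay in the direction of $a(i)$ only, and open $a(i)\to i$. For each port $j$ with $a(j)$ outside the relays, open $j\to a(j)$ independently with probability $1/2$. All other arcs are closed.

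Define the \emph{signal} at $y\in Y$ as the sum, over ports $j$ whose arc $j\to a(j)$ is open, of $w_j$ times the transmission from $a(j)$ to $y$. The signal at $a(i)$ is $\sum_j\varphi_jw_j$.

A block contains $a(j)$ for at most $2D\ell^6$ ports $j$. We can therefore choose at least $K/\ell^7$ blocks on one side of the central block, each containing some $a(j)$ with $\|w_j\|\ge1$. We can also arrange that no two are consecutive and that none is next to the central block.

Expose the blocks on that side from the far end inwards. Say that a chosen block \emph{succeeds} if it is not a relay, the next block is a relay, and the signal at its last spine vertex has norm at least $e^{-R^2}/2$. In a block that is not a relay, switching the arc of a port with $\|w_j\|\ge1$ changes this signal by at least $e^{-R^2}$, by Lemma~\ref{lem:local}. So each chosen block succeeds with probability at least $1/8$, given the blocks beyond it. The probability that none succeeds is at most $(7/8)^{K/\ell^7}\le R^{-4}$.

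Consider the first success, and condition on everything except the transmission $w$ of the relay which follows it. This transmission is still uniform. The signal at $a(i)$ has the form $\zeta wx+y$, where $\|x\|\ge e^{-R^2}/2$ and $\zeta$ is the transmission of the remaining path. By Lemma~\ref{lem:local}, $|\zeta|\ge e^{-R^2}$ and the values of $w$ are $e^{-R^2}$-separated. So at most one value of $w$ gives a signal of norm less than $e^{-R^3}$. The total failure probability is at most $2R^{-4}\le R^{-3}$.
\end{proof}

\end{document}
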